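\documentclass[12pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[centering,width=6in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\bw}{\mathbf w}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
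\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title{Self-conformal systems with optimal spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37C30 (Primary), 28A80, 42A38 (Secondary)}
\keywords{Self-conformal measures, spectral gaps, zeta functions, Jakobson--Naud conjecture, prime orbit theorem}

\begin{document}

\begin{abstract}
Polynomial Fourier decay for nonlinear self-conformal measures is proved using spectral gaps for twisted transfer operators. We find the exact size of these gaps for almost every (in the sense of prevalence) $C^\infty$ iterated function system on the line with disjoint images: at high frequencies there is square-root cancellation, and no more. If $\delta$ is the dimension of the attractor and $\eps>0$, then the zeta function has finitely many poles with real part above $\delta/2+\eps$, and infinitely many with real part above $\delta/2-\eps$. This is the behaviour that Jakobson and Naud conjectured for convex co-compact hyperbolic surfaces. We also prove a prime orbit theorem with error $O(e^{(\delta/2+\eps)T})$, and show that the exponent $\delta/2$ is sharp.
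\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $I=[0,1]$ and let $\A$ be a finite set with at least two elements. An iterated function system (IFS) is a tuple $\Phi=(f_a)_{a\in\A}$ of contractions of $I$. If the maps are smooth with non-vanishing derivative, then each positive probability vector $p$ determines a self-conformal measure $\mu=\sum_a p_af_a\mu$. The rate at which the Fourier transform of $\mu$ decays has been studied intensively; see the survey \cite{Sah}. For a word $w=w_1\cdots w_n$ over $\A$ we write
\[ f_w=f_{w_1}\circ\dots\circ f_{w_n},\qquad p_w=p_{w_1}\cdots p_{w_n},\qquad r_w=\|f_w'\|_\infty. \]

Baker and Banaji \cite{BB} showed that nonlinearity of the maps does not by itself give any rate. They constructed $C^\infty$ systems in which every $f_w''$ with $w$ non-empty has finitely many zeros, but $\widehat\mu$ tends to zero arbitrarily slowly along a sequence. Related examples appear in \cite{ABRS}. What does give a rate is cancellation in the sums
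\begin{equation}\label{e:basic}
\sum_{|w|=n}p_w|f_w'(x)|^{i\tau},
\end{equation}
which are the Fourier transforms of the distributions of $\log|f_w'(x)|$. Exponential decay in $n$, at a rate that is uniform for large $|\tau|$, is called a spectral gap. It is a main input to the polynomial Fourier decay theorems of \cite{AHW,BS,SS}. Sums of this type also control zeta functions and the distribution of periodic orbits, and improving the gap in that context was the reason why Bourgain and Dyatlov \cite{BD1} studied Fourier decay.

If the terms in \eqref{e:basic} had independent random phases, then the sum would have size about $\|p\|_2^n$, where $\|p\|_2^2=\sum_ap_a^2$. Our main results, Theorems~\ref{t:gap}, \ref{t:zeta} and~\ref{t:pot}, show that this heuristic gives the correct spectral gap for almost every smooth IFS, and work out the consequences.

We first explain what `almost every' means. Let $\cO$ be the open subset of $C^\infty(I)^\A$ consisting of those $\Phi$ for which $0<|f_a'|<1$ and the intervals $f_a(I)$ are pairwise disjoint subsets of $(0,1)$. The attractor of such a system is a Cantor set, and we denote its Hausdorff dimension by $\delta\in(0,1)$. Fix a $C^\infty$ function $\psi\ge0$ supported in $(-2,2)$ with
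\begin{equation}\label{e:psi}
\sum_{j\in\Z}\psi(x-j)=1,\qquad \sum_{j\in\Z}j\,\psi(x-j)=x.
\end{equation}
For example, one can convolve $\max\{0,1-|x|\}$ with an even mollifier. Let $X_{a,m,j}$ be independent random variables with a common $C^\infty$ density supported in $[-1,1]$, and define $H=(H_a)_{a\in\A}$ by
\begin{equation}\label{e:H}
H_a(x)=\sum_{m=1}^\infty\omega_m\sum_{j=-1}^{2^m+1}X_{a,m,j}\,\psi(2^mx-j),\qquad \omega_m=\exp(-m^{5/4}).
\end{equation}
The values of $H$ lie in a compact subset of $C^\infty(I)^\A$. We say that a property holds for \emph{almost every} $\Phi\in\cO$ if the exceptions lie in a Borel set $\mathcal E$ with $\PP(\Phi^*+H\in\mathcal E)=0$ for every $\Phi^*\in C^\infty(I)^\A$. Such a property is prevalent in $\cO$ in the sense of Hunt, Sauer and Yorke \cite{HSY}. In particular, it holds on a dense subset of $\cO$.

\subsection{Spectral gaps}
For $p\in(0,\infty)^\A$ and $s=\sigma+i\tau\in\C$, the twisted transfer operator on $C^1(I)$ is
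\[ \cL_{p,s}u(x)=\sum_{a\in\A}p_a|f_a'(x)|^su(f_a(x)). \]
Thus \eqref{e:basic} equals $\cL^n_{p,i\tau}1(x)$. The growth rate predicted by square-root cancellation is
\[ \Lambda(p,\sigma)=\lim_{n\to\infty}\Big(\sum_{|w|=n}p_w^2r_w^{2\sigma}\Big)^{1/(2n)}. \]
Note that $\Lambda(p,0)=\|p\|_2$. If $\one=(1,\dots,1)$, then $\Lambda(\one,\sigma)<1$ exactly when $\sigma>\delta/2$.

Under a suitable nonlinearity condition, the method of Dolgopyat \cite{Dol} shows that for large $|\tau|$ the spectral radius $\spr(\cL_{p,\sigma+i\tau})$ is smaller than its value at $\tau=0$ by a definite factor. This was carried out for Cantor sets by Naud \cite{Nau1}, and for overlapping systems in \cite{AHW,BS}. The gain is small and unspecified. Faure and Weich \cite{FW} studied the related operators in which the phase $\log|f_a'|$ is replaced by an arbitrary smooth function. They proved an explicit bound on the limiting spectral radius, and discussed the conjecture that its generic value is the square-root rate. This suggests the following question.

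\begin{ques}\label{q:gap}
For a typical $\Phi$, is it true that
\[ \limsup_{\tau\to\infty}\spr(\cL_{p,\sigma+i\tau})=\Lambda(p,\sigma)? \]
\end{ques}

Some systems must be excluded. Those constructed in \cite{BB} are smoothly conjugate to self-similar systems with a single contraction ratio, and so $\spr(\cL_{p,i\tau})=1$ for every probability vector $p$ and every $\tau$. Our first result answers Question~\ref{q:gap} positively.

\begin{thm}\label{t:gap}
The following statements hold.
\begin{enumerate}
\item\label{i:upper} For almost every $\Phi\in\cO$, for every compact $\cK\subset(0,\infty)^\A\times\R$ and every $\eps>0$, there exists $\tau_0$ such that
\[ \|\cL^n_{p,\sigma+i\tau}\|_{C^1\to C^1}\le|\tau|^2\big(e^\eps\Lambda(p,\sigma)\big)^n \]
for all $(p,\sigma)\in\cK$, $|\tau|\ge\tau_0$ and $n\ge0$.
\item\label{i:lower} For each $(p,\sigma)$, almost every $\Phi\in\cO$ satisfies
\[ \limsup_{\tau\to\infty}\spr(\cL_{p,\sigma+i\tau})=\Lambda(p,\sigma). \]
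\end{enumerate}
\end{thm}

In the sum-product approach to Fourier decay \cite{BD1,SS,BS}, one needs to know that the derivatives $f_w'(x)$ do not concentrate in exponentially short intervals. We obtain such an estimate with exponent $1$, down to an explicit scale.

\begin{cor}\label{c:nonconc}
For almost every $\Phi\in\cO$, for every positive probability vector $p$ and every $\eps>0$, there exists $C$ such that
\[ \sum\big\{p_w:\ |w|=n,\ \log|f_w'(x)|\in J\big\}\le C|J| \]
for all $n\ge1$, all $x\in I$, and all intervals $J$ of length $|J|\ge e^{\eps n}\|p\|_2^n$.
\end{cor}

\subsection{Zeta functions and periodic orbits}
For a non-empty word $w$, let $z_w$ be the fixed point of $f_w$. A prime orbit $\gamma$ is a class, under cyclic permutation, of non-empty words $w$ which are not powers of shorter words. Its length is $\ell(\gamma)=-\log|f_w'(z_w)|$. Define
\[ Z_n(p,s)=\sum_{|w|=n}p_w|f_w'(z_w)|^s \]
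and
\[ \zeta(s)=\prod_\gamma\big(1-e^{-s\ell(\gamma)}\big)^{-1}=\exp\sum_{n=1}^\infty\frac{Z_n(\one,s)}n. \]
The product converges for $\Re s>\delta$, and $1/\zeta$ extends holomorphically to $\Re s>\delta-1/2$ (see Lemma~\ref{l:det}). This half-plane contains the line $\Re s=\delta/2$.

The counterpart of $1/\zeta$ for a convex co-compact hyperbolic surface, with limit set of dimension $\delta$, is the Selberg zeta function. Let $G$ be the infimum of those $\sigma$ for which it has only finitely many zeros with $\Re s>\sigma$. Jakobson and Naud \cite{JN} conjectured that $G=\delta/2$. It is known that $G<\delta$ \cite{Nau1} and that $G<1/2$ \cite{BD2}. Naud \cite{Nau2} proved an improved density bound for zeros to the right of $\delta/2$. The threshold $\delta/2$ has been reached for the new zeros of random covers, but only in bounded regions \cite{CMN}. Lequen and Sahlsten \cite{LS} point out that even the best possible Fourier decay would, by the known route, improve on the bound $G\le\delta$ by only $\delta/8$. The same problem can be posed for iterated function systems.

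\begin{ques}\label{q:zeta}
For a typical $\Phi$, is $\delta/2$ the threshold between the half-planes containing finitely many poles of $\zeta$ and those containing infinitely many?
\end{ques}

The answer is again yes. To the best of our knowledge, this was not previously known for a single $\Phi\in\cO$.

\begin{thm}\label{t:zeta}
For almost every $\Phi\in\cO$ and every $\eps>0$, the following statements hold.
\begin{enumerate}
\item\label{i:fin} The function $\zeta$ has finitely many poles with $\Re s\ge\delta/2+\eps$. Moreover, for every $\eta>0$ we have $(\zeta'/\zeta)(\sigma+i\tau)=O(|\tau|^\eta)$ as $|\tau|\to\infty$, uniformly for $\delta/2+\eps\le\sigma\le2$.
\item\label{i:inf} The function $\zeta$ has infinitely many poles with $\Re s>\delta/2-\eps$.
\end{enumerate}
\end{thm}

Let $\pi(T)$ be the number of prime orbits of length at most $T$, and write $\Li(\rho,T)=\int_1^Te^{\rho u}u^{-1}\,du$. Dolgopyat's method gives $\pi(T)=\Li(\delta,T)+O(e^{(\delta-c)T})$ for some small $c>0$, see \cite{PS,Nau1}. For suspensions of expanding circle maps with a generic roof function, Tsujii \cite{Tsu} obtained an explicit exponent in the error term, which is at least three quarters of the entropy. In our setting we reach one half, as the Riemann hypothesis would for the primes.

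\begin{thm}\label{t:pot}
For almost every $\Phi\in\cO$ the following statements hold.
\begin{enumerate}
\item\label{i:pot} For every $\eps>0$,
\[ \pi(T)=\sum_\rho\Li(\rho,T)+O\big(e^{(\delta/2+\eps)T}\big), \]
where the sum is over the finitely many poles of $\zeta$ with $\Re\rho>\delta/2+\eps$, counted with multiplicity.
\item\label{i:potsharp} There is no $\sigma_0<\delta/2$ for which $\pi(T)$ equals a finite linear combination of functions $\Li(\rho,T)$ up to an error $O(e^{\sigma_0T})$.
\end{enumerate}
\end{thm}

The strategy of the proofs is as follows. To bound the spectral radius at frequency $\tau$, we must control words of length $n=B\log\tau$ for arbitrarily large $B$. Such words vastly outnumber the values that a phase can resolve at frequency $\tau$. We use only one level $m$ of the series \eqref{e:H}, with $\log\tau\approx m^{3/2}$. The coefficients at this level can change $f_a'$ on a single cylinder of depth $k\asymp m$ while hardly moving any point. The phase of a word then changes in proportion to the number of times that a particular subword of length $k+1$ occurs in it. Thus words with different subword counts give almost orthogonal terms. Since $\log n=o(k)$, the subword counts almost determine the word. High moments now give square-root cancellation, while second and fourth moments show that there is no more.

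The idea of averaging over a random phase in order to isolate diagonal terms appears in work of Naud \cite{Nau3}, who proved lower bounds on rates of mixing, and of Gossart \cite{Gos}, who proved a limit law for traces in a restricted range of times. Combining high moments with a net is standard in the construction of random measures with Fourier decay; see for example \cite{Eks}.

\subsection*{Analytic systems}
\begin{rem}
Our argument needs infinitely many independent perturbations, whose sizes decay much more slowly than those of an analytic function. It gives no explicit example, and it says nothing about analytic or M\"obius systems. In particular, the Jakobson--Naud conjecture for hyperbolic surfaces remains open.
\end{rem}

\subsection*{Structure of paper}
Section~\ref{s:upper} concerns upper bounds. After some deterministic preliminaries in Section~\ref{ss:prelim}, we deduce Corollary~\ref{c:nonconc} and the first part of each theorem from Proposition~\ref{p:upper} in Section~\ref{ss:mainupper}. That proposition is proved in Section~\ref{ss:proofupper}. Section~\ref{s:lower} concerns lower bounds, and contains the proof of the second part of each theorem.

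\subsection*{Notation}
We always write $s=\sigma+i\tau$. The set of finite words, including the empty word $\varnothing$, is $\A^*$. We write $v\preceq w$ if $v$ is a prefix of $w$, and $v^-$ for $v$ with its last letter removed. The notation $A\lesssim A'$ means that $A\le CA'$ for a constant $C$, and $A\asymp A'$ means that $A\lesssim A'\lesssim A$. Operator norms of powers of $\cL_{p,s}$ are taken on $C^1(I)$.

\section{Proofs of upper bounds}\label{s:upper}

\subsection{Preliminaries}\label{ss:prelim}
Fix $\Phi\in\cO$. Implied constants here and in Section~\ref{ss:mainupper} may depend on $\Phi$, are locally uniform in $(p,\sigma)$, and are independent of $\tau$. We use the standard bounded distortion estimates (see \cite[Chapters~4 and~5]{Fal}):
\begin{equation}\label{e:dist}
|f_w'(x)|\asymp r_w,\qquad |f_w''(x)|\lesssim r_w,\qquad r_vr_w\lesssim r_{vw}\le r_vr_w.
\end{equation}
They imply that
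\begin{equation}\label{e:pressure}
\sum_{|w|=n}p_w^2r_w^{2\sigma}\asymp\Lambda(p,\sigma)^{2n}.
\end{equation}
Bowen's formula gives $\Lambda(\one,\delta/2)=1$. Moreover, the conformal measure gives mass $\asymp r_w^\delta$ to $f_w(I)$, so for $T>0$ and $n\ge0$,
\begin{equation}\label{e:stop}
\sum_{w:\ r_w\le e^{-T}<r_{w^-}}r_w^\delta\asymp1\asymp\sum_{|w|=n}r_w^\delta.
\end{equation}
Set $\beta=(1-\delta)/2\in(0,1/2)$. Then $\Lambda(p,\sigma+\beta)<\Lambda(p,\sigma)$. Since $2-2\beta>\delta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:CS}
\sum_{|w|=n}p_wr_w^{\sigma+1}\lesssim\Lambda(p,\sigma+\beta)^n.
\end{equation}
For $|v|\le n$ define
\[ G_{v,n}(x)=\sum_{|w|=n,\ v\preceq w}p_w|f_w'(x)|^s=\cL_{p,s}^{n-|v|}\big(p_v|f_v'|^s\big)(x), \]
and let $y_v=f_v(0)$.

The first lemma is due to Ruelle \cite{Rue}, and we include the short proof.

\begin{lem}\label{l:ruelle}
For $n\ge1$ we have
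\[ |Z_n(p,s)|\lesssim(1+|\tau|)\sum_{h=0}^n\|\cL_{p,s}^{n-h}\|\,\Lambda(p,\sigma+\beta)^h. \]
\end{lem}

\begin{proof}
Put $z_\varnothing=0$ and $Y_h=\sum_{|v|=h}G_{v,n}(z_v)$. Then $Y_0=\cL^n_{p,s}1(0)$, $Y_n=Z_n(p,s)$, and
\[ Y_h-Y_{h-1}=\sum_{|v|=h}\big(G_{v,n}(z_v)-G_{v,n}(z_{v^-})\big). \]
Both $z_v$ and $z_{v^-}$ lie in $f_{v^-}(I)$, so they are $O(r_v)$ apart. By \eqref{e:dist}, the $C^1$ norm of $p_v|f_v'|^s$ is $O((1+|\tau|)p_vr_v^\sigma)$. The result now follows from \eqref{e:CS}.
\end{proof}

We also need to continue $1/\zeta$ with a bound on its growth. The following proof is a discrete version of the kneading determinant construction of Baladi and Ruelle \cite{BR}. The facts about trace class operators that we use can be found in \cite[Chapter~3]{Sim}.

\begin{lem}\label{l:det}
Fix $p$. The function
\[ D(z,s)=\exp\Big(-\sum_{n=1}^\infty\frac{z^n}nZ_n(p,s)\Big), \]
initially defined for small $z$, extends holomorphically to the set of $(z,s)$ with $|z|\Lambda(p,\sigma+\beta)<1$. On this set $\log|D(z,s)|\lesssim1+|\tau|$, locally uniformly in $(z,\sigma)$. In particular, when $p=\one$, the function $1/\zeta(s)=D(1,s)$ is holomorphic for $\Re s>\delta/2-\beta=\delta-1/2$.
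\end{lem}

\begin{proof}
For $u\colon\A^*\to\C$ let $\nabla u(\varnothing)=u(\varnothing)$, and let $\nabla u(v)=u(v)-u(v^-)$ for $v\ne\varnothing$. Consider the Hilbert space with norm
\[ \|u\|^2=\sum_{v\in\A^*}|\nabla u(v)|^2r_v^{-2\beta}. \]
The indicator functions $\chi_v$ of the sets $\{w:v\preceq w\}$ form an orthogonal basis, with $\|\chi_v\|=r_v^{-\beta}$. Since $\sum_{v\preceq w}r_v^{2\beta}\lesssim1$, we have $\sup|u|\lesssim\|u\|$. Write $g_w=p_w|f_w'|^s$, and define operators $L$, $U$ and $R$ by
\[ Lu(v)=\sum_ag_a(y_v)u(av),\qquad \nabla(Uu)(v)=\sum_ag_a(y_v)\nabla u(av),\qquad R=L-U. \]

We have $\nabla(Ru)(\varnothing)=\sum_ag_a(0)u(\varnothing)$, while for $v\ne\varnothing$,
\[ \nabla(Ru)(v)=\sum_a\big(g_a(y_v)-g_a(y_{v^-})\big)u(av^-). \]
Thus $R$ is the sum of the rank one operators $u\mapsto\nabla(Ru)(v)\chi_v$, which have norms $O((1+|\tau|)r_v^{1-\beta})$. As $1-\beta>\delta$, the operator $R$ is trace class, with trace norm $\|R\|_1\lesssim1+|\tau|$.

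Next, $\nabla(U^nu)(v)=\sum_{|w|=n}g_w(y_v)\nabla u(wv)$. By Cauchy--Schwarz and \eqref{e:dist},
\[ |\nabla(U^nu)(v)|^2r_v^{-2\beta}\lesssim\Big(\sum_{|w|=n}p_w^2r_w^{2\sigma+2\beta}\Big)\sum_{|w|=n}|\nabla u(wv)|^2r_{wv}^{-2\beta}. \]
Summing over $v$ gives $\|U^n\|\lesssim\Lambda(p,\sigma+\beta)^n$. Both $U$ and $R$ depend holomorphically on $s$, in the operator norm and the trace norm respectively. Hence
\[ \widetilde D(z,s)=\det\big(1-z(1-zU)^{-1}R\big) \]
is holomorphic on the stated set, and $\log|\widetilde D|\le|z|\,\|(1-zU)^{-1}\|\,\|R\|_1\lesssim1+|\tau|$.

It remains to identify $\widetilde D$. We have $\widetilde D=\det((1-zU)^{-1}(1-zL))$. Taking the logarithmic derivative in $z$ shows that for small $z$,
\[ \widetilde D=\exp\Big(-\sum_{n\ge1}\frac{z^n}n\tr(L^n-U^n)\Big). \]
In the basis $(\chi_v)$, the diagonal entries of $U^n$ vanish and those of $L^n$ are $\nabla(L^n\chi_v)(v)$. For $n\ge1$, the value $L^nu(v)$ depends only on the values of $u$ at words longer than $v$. Therefore $\sum_aL^n\chi_{va}(v)=L^n\chi_v(v)$, and the sum of the diagonal entries telescopes:
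\[ \sum_{|v|\le h}\nabla(L^n\chi_v)(v)=\sum_{|v|=h}L^n\chi_v(v)=\sum_{|w|=n}\ \sum_{|v|=h,\ v\preceq wv}g_w(y_v). \]
The only word $v$ of length $h$ with $v\preceq wv$ is the prefix of $www\cdots$ of that length. For this word, $y_v\to z_w$ as $h\to\infty$. So $\tr(L^n-U^n)=Z_n(p,s)$, and $\widetilde D=D$.
\end{proof}

\subsection{Main proofs}\label{ss:mainupper}
All of our upper bounds follow from the next statement.

\begin{prop}\label{p:upper}
For almost every $\Phi\in\cO$ the following holds. For every compact $\cK\subset(0,\infty)^\A\times\R$, every $B\ge1$ and every $\eps>0$, there exists $\tau_0$ such that if $(p,\sigma)\in\cK$, $|\tau|\ge\tau_0$, $1\le n\le B\log|\tau|$ and $|v|\le n$, then
\[ |Z_n(p,s)|\le|\tau|^\eps\Lambda(p,\sigma)^n\qquad\text{and}\qquad\|G_{v,n}\|_\infty\le|\tau|^\eps p_vr_v^\sigma\Lambda(p,\sigma)^{n-|v|}. \]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:gap}~\eqref{i:upper} assuming Proposition~\ref{p:upper}]
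Write $\cL=\cL_{p,s}$ and $\Lambda=\Lambda(p,\sigma)$. Let $B=3/\eps$, let $|\tau|$ be large, and let $1\le n\le B\log|\tau|$. For $u\in C^1(I)$, telescoping along the prefixes of each word gives
\begin{align*}
\cL^nu(x)={}&u(0)G_{\varnothing,n}(x)+\sum_{1\le|v|\le n}\big(u(y_v)-u(y_{v^-})\big)G_{v,n}(x)\\
&+\sum_{|w|=n}p_w|f_w'(x)|^s\big(u(f_w(x))-u(y_w)\big).
\end{align*}
The differences of values of $u$ are $O(r_v\|u'\|_\infty)$ and $O(r_w\|u'\|_\infty)$ respectively. Proposition~\ref{p:upper} with exponent $1/2$, together with \eqref{e:CS}, therefore gives
\[ \|\cL^nu\|_\infty\lesssim n|\tau|^{1/2}\Lambda^n\|u\|_{C^1}. \]

Now $(\cL u)'=\mathcal Mu'+\mathcal Nu$, where
\[ \mathcal Mu=\sum_ap_a|f_a'|^sf_a'\cdot u\circ f_a,\qquad\mathcal Nu=\sum_ap_a(|f_a'|^s)'\cdot u\circ f_a. \]
With respect to the supremum norm, $\mathcal N$ has norm $O(|\tau|)$, and $\mathcal M^h$ has norm $O(\Lambda^h)$ by \eqref{e:CS}. Since
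\[ (\cL^nu)'=\mathcal M^nu'+\sum_{h=0}^{n-1}\mathcal M^h\mathcal N\cL^{n-1-h}u, \]
we obtain $\|\cL^n\|\lesssim n^2|\tau|^{3/2}\Lambda^n$. So for large $|\tau|$ we have $\|\cL^n\|\le|\tau|^2\Lambda^n$ whenever $0\le n\le n_0\coloneqq\lfloor B\log|\tau|\rfloor$.

Our choice of $B$ ensures that $|\tau|^2\le e^{\eps n_0}$, so $\|\cL^{n_0}\|\le(e^\eps\Lambda)^{n_0}$. Writing an arbitrary $n$ as a multiple of $n_0$ plus a remainder completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nonconc}]
Let $\eta>0$. There exists $\tau_0$ such that for all $|\tau|\ge\tau_0$ and $n\ge1$,
\[ \|\cL^n_{p,i\tau}1\|_\infty\le|\tau|^\eta(e^\eta\|p\|_2)^n. \]
Indeed, for $n\le4\eta^{-1}\log|\tau|$ this follows from Proposition~\ref{p:upper}, and for larger $n$ it follows from Theorem~\ref{t:gap}~\eqref{i:upper} with $\eta/2$ in place of $\eps$. We may assume that $|J|\le1$. By Esseen's concentration inequality, the sum to be estimated is
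\[ \lesssim|J|\int_{|\tau|\le1/|J|}|\cL^n_{p,i\tau}1(x)|\,d\tau\lesssim\tau_0|J|+|J|^{-\eta}(e^\eta\|p\|_2)^n. \]
Choose $\eta$ so small that $e^\eta\|p\|_2^{-\eta}\le e^\eps$. Since $|J|\ge e^{\eps n}\|p\|_2^n$, the last term is then at most $|J|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zeta}~\eqref{i:fin}]
Let $p=\one$ and $\delta/2+\eps/2\le\sigma\le3$. In this range $\Lambda(\one,\sigma)$ is bounded away from $1$. By Theorem~\ref{t:gap}~\eqref{i:upper} and Lemma~\ref{l:ruelle}, there exists $\theta<1$ such that $|Z_n(\one,s)|\lesssim|\tau|^3\theta^n$ for all $n$ and all large $|\tau|$.

We use this bound for $n>B\log|\tau|$, where $B=3/\log(1/\theta)+1$, and use Proposition~\ref{p:upper} for the remaining $n$. For every $\eta>0$ we obtain
\[ \sum_{n\ge1}|Z_n(\one,s)|\lesssim|\tau|^\eta. \]
Thus the series defining $D(z,s)$ converges for $|z|\le1$. Hence $1/\zeta(s)=D(1,s)\ne0$, and $\sum_nZ_n(\one,s)/n$ is a holomorphic branch of $\log\zeta$ of size $O(|\tau|^\eta)$. Cauchy's estimate gives the bound on $\zeta'/\zeta$. Finally, $1/\zeta$ has no zeros with $\sigma>\delta$, and it has finitely many in each compact subset of $\Re s>\delta-1/2$.
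\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pot}~\eqref{i:pot}]
Let $\Psi(T)$ be the sum of $\ell(\gamma)$ over the pairs $(\gamma,j)$ with $j\ge1$ and $j\ell(\gamma)\le T$. For $0<\Delta<1$, Perron's formula gives
\[ \Psi_\Delta(T)\coloneqq\frac1\Delta\int_T^{T+\Delta}\Psi(u)\,du=-\frac1{2\pi i}\int_{\Re s=2}\frac{\zeta'}\zeta(s)\,e^{sT}\,\frac{e^{s\Delta}-1}{\Delta s^2}\,ds. \]
Choose $\sigma_1\in(\delta/2,\delta/2+\eps/2)$ so that $\zeta$ has no pole on the line $\Re s=\sigma_1$, and let $0<\eta<\min\{\eps,1/2\}$. By Theorem~\ref{t:zeta}~\eqref{i:fin} we can move the contour to this line. The last factor in the integrand is $O(\min\{|s|^{-1},\Delta^{-1}|s|^{-2}\})$, and all poles have real part at most $\delta$. Therefore
\[ \Psi_\Delta(T)=\sum_{\Re\rho>\sigma_1}\frac{e^{\rho T}}\rho+O\big(\Delta e^{\delta T}+\Delta^{-\eta}e^{\sigma_1T}\big). \]
Take $\Delta=e^{-\delta T/2}$ and use the inequalities $\Psi_\Delta(T-\Delta)\le\Psi(T)\le\Psi_\Delta(T)$. This gives
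\[ \Psi(T)=\sum_{\Re\rho>\delta/2+\eps}\frac{e^{\rho T}}\rho+O\big(e^{(\delta/2+\eps)T}\big). \]
The pairs with $j\ge2$ contribute $O(T\Psi(T/2))=O(Te^{\delta T/2})$. So the same formula holds for $\sum_{\ell(\gamma)\le T}\ell(\gamma)$, and the result follows by partial summation.
\end{proof}

\subsection{Proof of Proposition~\ref{p:upper}}\label{ss:proofupper}
We first set up a framework which will also be used for the lower bounds. For $0<\kappa<1/2$, let $\cO_\kappa$ be the set of $\Phi\in\cO$ such that $\kappa\le|f_a'|\le1-\kappa$ and the intervals $f_a(I)$ are at distance at least $\kappa$ from each other and from $\{0,1\}$. Fix $\Phi^*\in C^\infty(I)^\A$, $\kappa\in(0,1/4)$ and $B\ge3$, and let $\Phi=\Phi^*+H$. Implied constants, and terms $o(\cdot)$ as $m\to\infty$, may now depend on $\Phi^*$, $\kappa$, $B$ and the integers $q$ and $l$ below. They do not depend on the random coefficients.

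Let $m$ be large, and condition on the coefficients in \eqref{e:H} at all levels other than $m$. Write $t=(t_{a,j})$ for the vector of coefficients at level $m$, write $\Phi_t$ for the resulting system, and let $\PP_m$ and $\E_m$ denote probability and expectation with respect to $t$. The systems $\Phi_t$ lie in a fixed bounded subset of $C^\infty(I)^\A$, and
\begin{equation}\label{e:close}
\|\Phi_t-\Phi_0\|_{C^0}\le\omega_m,\qquad\|\Phi_t-\Phi_0\|_{C^1}\lesssim2^m\omega_m.
\end{equation}
Call the conditioning \emph{admissible} if $\Phi_t\in\cO_\kappa$ whenever all $|t_{a,j}|\le1$. If $\Phi\in\cO_{2\kappa}$ and $m$ is large, then the conditioning is admissible. We assume admissibility in all statements about $\PP_m$ and $\E_m$. Set
\[ N=Bm^{3/2},\qquad k=\Big\lfloor\frac m{2\log_2(1/\kappa)}\Big\rfloor, \]
and let $\cW$ be the set of non-empty words of length at most $N$. The intervals $f_u(I)$ with $u\in\A^k$ have length at most $(1-\kappa)^k$, and their mutual distances are at least $\kappa^k\ge2^{-m/2}$.

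To each $w\in\cW$, of length $n$ say, we attach a point $x_n$ and an extension $\widehat w$ of $w$. We do this for all words at once, in one of two ways.
\begin{itemize}
\item In the \emph{open case} we fix $b\in\A^k$ and $x\in I$, and let $x_n=f_b(x)$ and $\widehat w=wb$.
\item In the \emph{periodic case} we let $x_n=z_w$ and $\widehat w=www\cdots$.
\end{itemize}
Here all maps belong to $\Phi_t$. Define $x_{h-1}=f_{w_h}(x_h)$ for $h=n,\dots,1$, and let
\[ \ell_w(t)=-\log|f_w'(x_n)|=-\sum_{h=1}^n\log|f_{w_h}'(x_h)|. \]
The \emph{windows} of $w$ are the words $\widehat w_h\widehat w_{h+1}\cdots\widehat w_{h+k}$ for $1\le h\le n$. Let $\bn(w)\in\Z^{\A^{k+1}}$ record the number of times that each word of length $k+1$ occurs as a window. In both cases,
\begin{equation}\label{e:window}
x_h\in f_{\widehat w_{h+1}\cdots\widehat w_{h+k}}(I)\qquad\text{for }1\le h\le n.
\end{equation}

We consider sums of the form
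\begin{equation}\label{e:S}
S=\sum_{w\in\cW}a_w(t)e^{-i\tau\ell_w(t)},\qquad a_w(t)=c_w\,\ell_w(t)^\alpha e^{-\sigma\ell_w(t)},
\end{equation}
where $c_w\ge0$, $\alpha\in[0,N]$ is an integer, $|\sigma|\le B$ and $\tau\ge\exp(m^{3/2})$. Write
\[ A_w=a_w(0),\qquad V=\sum_{w\in\cW}A_w^2. \]
By \eqref{e:close}, each point $x_h$ moves by $O(\omega_m)$ as $t$ varies, so $|\ell_w(t)-\ell_w(0)|\lesssim N2^m\omega_m$. Since $\ell_w\ge\kappa$, it follows that
\begin{equation}\label{e:frozen}
a_w(t)=(1+o(1))A_w
\end{equation}
uniformly in $w$ and $t$. For a tuple $\bw=(w^1,\dots,w^q)\in\cW^q$, let $\bn(\bw)$ and $\ell_\bw$ be the sums, and $a_\bw$ and $A_\bw$ the products, of the corresponding quantities for $w^1,\dots,w^q$. Then
\[ \E_m|S|^{2q}=\sum_{\bw,\bv\in\cW^q}\Gamma(\bw,\bv),\qquad\text{where }\ \Gamma(\bw,\bv)=\E_m\big(a_\bw a_\bv e^{-i\tau(\ell_\bw-\ell_\bv)}\big). \]
The following lemma is the key step.

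\begin{lem}\label{l:orth}
If $\bn(\bw)\ne\bn(\bv)$, then $|\Gamma(\bw,\bv)|\lesssim\tau^{-l}A_\bw A_\bv$ for every $l\ge1$.
\end{lem}

\begin{proof}
Choose $a\in\A$ and $u\in\A^k$ such that the entry $\Xi$ of $\bn(\bw)-\bn(\bv)$ at the word $au$ is non-zero. Let $J$ be the interval $f_u(I)$ for the system $\Phi_0$, and fix $c\in J$. Define
\[ g(x)=\sum_{j=-1}^{2^m+1}e_j\psi(2^mx-j),\qquad e_j=\begin{cases}2^{-m}j-c&\text{if }\dist(2^{-m}j,J)\le3\cdot2^{-m},\\0&\text{otherwise.}\end{cases} \]
By \eqref{e:psi}, we have $g(x)=x-c$ at all points of $I$ within distance $2^{-m}$ of $J$. The function $g$ vanishes within distance $2^{-m}$ of all the other intervals $f_{u'}(I)$, $u'\in\A^k$, of the system $\Phi_0$. Also $\|g\|_\infty\lesssim(1-\kappa)^k$. As $t$ varies, all of these intervals move by $O(\omega_m)=o(2^{-m})$. So \eqref{e:window} shows that, for every $t$,
\begin{equation}\label{e:gprime}
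g'(x_h)=\begin{cases}1&\text{if }\widehat w_{h+1}\cdots\widehat w_{h+k}=u,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\partial=\sum_je_j\,\partial/\partial t_{a,j}$. This is differentiation in the direction that adds $\omega_mg$ to $f_a$. For each $l$, the $C^l$ norm of $\omega_mg$ is bounded independently of $m$.

The points $x_h$ are determined by relations of the form $x'=f_{a'}(x'')$. In the open case these form a chain starting from the point $x$, which does not depend on $t$, and in the periodic case they form a cycle. Applying $\partial^l$ to such a relation gives $\partial^lx'=f_{a'}'(x'')\,\partial^lx''$ plus terms involving only lower order derivatives of $x''$. Since $|f_{a'}'|\le1-\kappa$, induction on $l$ gives $|\partial^lx_h|\lesssim1$. When $l=1$ the additional term is at most $\omega_m\|g\|_\infty$, so $|\partial x_h|\lesssim\omega_m(1-\kappa)^k$. It follows that for $l\ge1$,
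\begin{equation}\label{e:higher}
|\partial^l\ell_w|\lesssim N,\qquad|\partial^la_w|\lesssim N^{2l}A_w,
\end{equation}
and that
\[ \partial\ell_w=-\omega_m\sum_{h:\ w_h=a}\frac{g'(x_h)}{f_a'(x_h)}+O\big(\omega_mN(1-\kappa)^k\big). \]

Let $\lambda$ be the value of $f_a'(c)$ for the system $\Phi_0$. At every point where \eqref{e:gprime} is non-zero, we have $f_a'(x_h)=\lambda+O((1-\kappa)^k)$. Hence the phase $\Theta=\ell_\bw-\ell_\bv$ satisfies
\[ \partial\Theta=-\omega_m\Big(\frac\Xi\lambda+O\big(N(1-\kappa)^k\big)\Big). \]
Now $|\Xi|\ge1$, $|\lambda|<1$ and $N(1-\kappa)^k\to0$. So for large $m$ we have $|\partial\Theta|\ge\omega_m/2$ for every $t$.

The density $\varrho$ of $t$ is a product of copies of one smooth compactly supported function. Since $\sum_j|e_j|\lesssim2^m$, we have $\|\partial^l\varrho\|_{L^1}\lesssim2^{lm}$. Integrating by parts $l$ times gives
\[ |\Gamma(\bw,\bv)|\le\tau^{-l}\int\Big|\Big(\partial\circ\frac1{\partial\Theta}\Big)^l(a_\bw a_\bv\varrho)\Big|\,dt\lesssim\Big(\frac{2^mN^2}{\tau\omega_m^2}\Big)^lA_\bw A_\bv. \]
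Here we used \eqref{e:higher}, and the fact that each term in the expansion of the integrand contains at most $2l$ factors $1/\partial\Theta$. Since $\log(2^mN^2\omega_m^{-2})=O(m^{5/4})=o(\log\tau)$ and $l$ is arbitrary, the lemma follows.
\end{proof}

Call $\bw,\bv\in\cW^q$ \emph{equivalent} if $\bn(\bw)=\bn(\bv)$.

\begin{lem}\label{l:moments}
The following statements hold.
\begin{enumerate}
\item\label{i:offdiag} The sum of $|\Gamma(\bw,\bv)|$ over all inequivalent pairs is $o(V^q)$.
\item\label{i:diag} If $\mathcal B\subset\cW^q$ is a union of equivalence classes, then the sum of $|\Gamma(\bw,\bv)|$ over all equivalent pairs in $\mathcal B$ is at most $e^{o(m)}\sum_{\bw\in\mathcal B}A_\bw^2$.
\end{enumerate}
In particular, $\E_m|S|^{2q}\le e^{o(m)}V^q$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:orth} and Cauchy--Schwarz, the sum in \eqref{i:offdiag} is $O(\tau^{-l}(\#\cW)^qV^q)$. Since $\#\cW=e^{O(N)}\le\tau^{O(1)}$, it suffices to take $l$ large.

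For \eqref{i:diag}, fix $\bw$ and suppose that $\bv$ is equivalent to $\bw$. Each word in $\bv$ is determined by its length and by its windows at positions $1,k+2,2k+3,\dotsc$. Each of these windows is one of the at most $qN$ windows occurring in $\bw$. So the number of possibilities for $\bv$ is at most
\[ \big(N(qN)^{N/k+1}\big)^q=\exp\big(O(m^{1/2}\log m)\big)=e^{o(m)}. \]
Now use the bound $|\Gamma(\bw,\bv)|\lesssim A_\bw^2+A_\bv^2$, which follows from \eqref{e:frozen}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
By complex conjugation it suffices to treat $\tau>0$. It also suffices to consider countably many choices of $\cK$, $\eps$ and the constant in the proposition, which we now call $B_0$. Since $\Lambda$ is continuous in $\Phi$, the exceptional set is Borel. So we fix $\cK$, $\eps$, $B_0$, $\Phi^*$ and $\kappa$, and show that the conclusion holds almost surely on the event $\Phi\in\cO_{2\kappa}$. Choose $B\ge3B_0$ so that $\cK\subset[1/B,B]^\A\times[-B,B]$.

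For large $m$, consider the frequencies with $m^{3/2}\le\log\tau\le(m+1)^{3/2}$, and note that $B_0\log\tau\le N$ for all of them. For $1\le n\le N$, $|v|\le n$, $b\in\A^k$ and $x\in I$, the sums
\begin{equation}\label{e:twosums}
Z_n(p,s)\qquad\text{and}\qquad G_{v,n}(f_b(x))
\end{equation}
have the form \eqref{e:S} with $\alpha=0$, in the periodic and open cases respectively. By \eqref{e:dist}, \eqref{e:pressure} and \eqref{e:frozen}, the corresponding values of $V^{1/2}$ are comparable to
\begin{equation}\label{e:twosizes}
\Lambda(p,\sigma)^n\qquad\text{and}\qquad p_vr_v^\sigma\Lambda(p,\sigma)^{n-|v|},
\end{equation}
where these quantities are computed for $\Phi$ itself. Fix all the parameters. By Lemma~\ref{l:moments} and Markov's inequality, the conditional probability that a sum in \eqref{e:twosums} exceeds $\tau^{\eps/2}$ times the corresponding quantity in \eqref{e:twosizes} is at most $e^{o(m)}\exp(-q\eps m^{3/2})$.

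The partial derivatives of the sums \eqref{e:twosums} with respect to $\tau$, $\sigma$, $p$ and $x$ are at most $e^{O(N)}$. The quantities \eqref{e:twosizes} are at least $e^{-O(N)}$, and change by a bounded factor when $(p,\sigma)$ moves by $1/N$. Consequently, there is a constant $C$ such that a bound at all points of a net of mesh $e^{-CN}$ in $(\tau,\sigma,p,x)$ implies the same bound everywhere, up to a constant factor. The total number of choices of a net point and of $n$, $v$ and $b$ is at most $\exp(C'm^{3/2})$, where $C'$ does not depend on $q$.

Take $q>(C'+2)/\eps$. The probability that the conditioning at level $m$ is admissible and one of these bounds fails is then summable in $m$. By the Borel--Cantelli lemma, almost surely on the event $\Phi\in\cO_{2\kappa}$, for all large $m$ and all values of the parameters, each sum in \eqref{e:twosums} is at most $O(\tau^{\eps/2})$ times the corresponding quantity in \eqref{e:twosizes}. This proves the bound on $Z_n$.

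It remains to bound $G_{v,n}(x)$ for arbitrary $x\in I$. Note that $e^{O(k)}=\tau^{o(1)}$. If $n-|v|\le k$, then the triangle inequality gives the required bound. Otherwise we write
\[ G_{v,n}(x)=\sum_{b\in\A^k}p_b|f_b'(x)|^sG_{v,n-k}(f_b(x)). \]
Applying the previous paragraph to each term gives the required bound with the factor $e^{O(k)}\tau^{\eps/2}$, which is at most $\tau^\eps$ for large $m$.
\end{proof}

\section{Proofs of lower bounds}\label{s:lower}

\subsection{Main proofs}
The second part of each theorem will follow from the next proposition. Detecting zeros through high derivatives of a logarithm is a classical device from analytic number theory, associated with Linnik and Tur\'an.

\begin{prop}\label{p:lower}
Fix $(p,\sigma)$. For almost every $\Phi\in\cO$ and every integer $B_0\ge1$, each of the following inequalities holds along some sequence of pairs $(n,\tau)$ with $\tau\to\infty$ and $\tau\le e^{n/B_0}$:
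\begin{enumerate}
\item\label{i:Zlarge} $|Z_n(p,\sigma+i\tau)|\ge e^{-o(n)}\Lambda(p,\sigma)^n$;
\item\label{i:zetalarge} $|(\log\zeta)^{(n)}(3+i\tau)|\ge e^{-o(n)}\,n!\,(3-\delta/2)^{-n}$.
\end{enumerate}
\end{prop}

We use the Borel--Carath\'eodory inequality in the following form. If $F$ is holomorphic in the disc $|z-z_0|<R$ and satisfies $\Re F\le M$ there, then for $n\ge1$,
\begin{equation}\label{e:BC}
|F^{(n)}(z_0)|\le2\,n!\,R^{-n}\big(M-\Re F(z_0)\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:gap}~\eqref{i:lower} assuming Proposition~\ref{p:lower}]
By the first part of the theorem, the limit superior is at most $\Lambda(p,\sigma)$. Suppose that it is strictly smaller. Then there exists $\theta$ with $\Lambda(p,\sigma+\beta)<\theta<\Lambda(p,\sigma)$ such that $\spr(\cL_{p,s})\le\theta$ for all large $\tau$.

For such $\tau$, Lemma~\ref{l:ruelle} shows that $F(z)=-\sum_nz^nZ_n(p,s)/n$ converges for $|z|<1/\theta$. By Lemma~\ref{l:det}, we have $\Re F=\log|D|\lesssim\tau$ on this disc. Thus \eqref{e:BC} gives $|Z_n(p,s)|\lesssim n\tau\theta^n$, with a constant independent of $n$ and $\tau$. This contradicts Proposition~\ref{p:lower}~\eqref{i:Zlarge} when $B_0$ is so large that $\theta e^{1/B_0}<\Lambda(p,\sigma)$.
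\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:zeta}~\eqref{i:inf} assuming Proposition~\ref{p:lower}]
Suppose that $\zeta$ has finitely many poles with $\Re s>\sigma_0$, where $\delta-1/2<\sigma_0<\delta/2$. For large $\tau$, the function $F=-\log\zeta$ then extends holomorphically to the disc with centre $3+i\tau$ and radius $3-\sigma_0$. It is $O(1)$ at the centre, and $\Re F\lesssim\tau$ on the disc by Lemma~\ref{l:det}. By \eqref{e:BC},
\[ |(\log\zeta)^{(n)}(3+i\tau)|\lesssim\tau\,n!\,(3-\sigma_0)^{-n}. \]
This contradicts Proposition~\ref{p:lower}~\eqref{i:zetalarge} when $e^{1/B_0}<(3-\sigma_0)/(3-\delta/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pot}~\eqref{i:potsharp}]
Suppose that there is such a formula. We may assume that $\max\{0,\delta-1/2\}<\sigma_0<\delta/2$. Let
\[ Q(s)=\sum_\gamma\ell(\gamma)e^{-s\ell(\gamma)}=\int_0^\infty Te^{-sT}\,d\pi(T). \]
A term $\Li(\rho,T)$ contributes $e^{\rho-s}/(s-\rho)$ to this integral. After integration by parts, the error term contributes a function which is holomorphic for $\Re s>\sigma_0$. Thus $Q$ continues meromorphically to this half-plane with finitely many poles.

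The same is then true of $-(\zeta'/\zeta)(s)=\sum_{j\ge1}Q(js)$, because the terms with $j\sigma_0>2$ have a holomorphic sum. This contradicts Theorem~\ref{t:zeta}~\eqref{i:inf}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:lower}}
We return to the setting of Section~\ref{ss:proofupper}, in the periodic case. Given $\tilde p\in(0,\infty)^\A$ and $\tilde\sigma\in\R$, let $\nu_n$ be the probability measure on $\A^n$ which gives $w$ mass proportional to $\tilde p_wr_w^{\tilde\sigma}$, where $r_w$ is computed for $\Phi_0$. We assume that $(\tilde p,\tilde\sigma)$ lies in a fixed compact set, on which constants may depend.

\begin{lem}\label{l:anti}
Let $S$ be as in \eqref{e:S}. Suppose that $c_w$ is invariant under cyclic permutations of $w$, that $c_w=0$ whenever $|w|<2k$, and that
\begin{equation}\label{e:spread}
A_w^2\lesssim N^2V\nu_{|w|}(w)\qquad\text{for all }w\in\cW.
\end{equation}
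Then $\PP_m(|S|^2\ge V/3)\ge1/10$ for all large $m$.
\end{lem}

\begin{proof}
We may assume that $V>0$. Call $w$ \emph{simple} if its $|w|$ cyclic subwords of length $k$ are distinct. Call a pair $(w,w')$ \emph{simple} if the $|w|+|w'|$ cyclic subwords of length $k$ of the two words are all distinct. These subwords are the first $k$ letters of the windows, so simplicity depends only on the equivalence class.

We first show that words and pairs which are not simple carry little weight. By \eqref{e:dist}, changing one letter of a word changes its $\nu_n$-mass by a bounded factor. So there exists $c>0$ such that, conditionally on any set of the other letters, a given letter takes a given value with probability at most $1-c$. Hence, conditionally on the remaining letters, any $k$ letters take prescribed values with probability at most $(1-c)^k$.

Suppose that $n\ge2k$, and that the cyclic subwords of length $k$ of $w\in\A^n$ starting at positions $h$ and $h+d$ agree, where $1\le d\le n/2$. Then the $k$ letters starting at $h+d$ are determined by the $d$ letters starting at $h$. These two sets of positions are disjoint, because $d+k\le n$. It follows that the words which are not simple have $\nu_n$-mass at most $N^2(1-c)^k$. Similarly, two independent words have a common cyclic subword of length $k$ with probability at most $N^2(1-c)^k$. Since $k\asymp m$, assumption \eqref{e:spread} gives some $c'>0$ with
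\begin{equation}\label{e:notsimple}
\sum_{w\text{ not simple}}A_w^2\lesssim e^{-c'm}V,\qquad\sum_{(w,w')\text{ not simple}}A_w^2A_{w'}^2\lesssim e^{-c'm}V^2.
\end{equation}

Now regard each window as a directed edge from its first $k$ letters to its last $k$ letters. Every word then defines a closed walk. A simple word defines a cycle without repeated vertices, and a simple pair defines two disjoint such cycles. Therefore the words equivalent to a simple word $w$ are its $|w|$ cyclic permutations. The pairs equivalent to a simple pair $(w,w')$ are the $2|w||w'|$ pairs obtained by permuting each word cyclically and possibly exchanging the two. None of these operations changes the functions $\ell_\bw$ and $a_\bw$. So by \eqref{e:frozen}, we have $\Gamma(\bw,\bv)=(1+o(1))A_\bw^2$ whenever $\bw$ is simple and $\bv$ is equivalent to $\bw$.

Let $V'=\sum_w|w|A_w^2$, so that $V\le V'\le NV$. Combining the previous paragraph with \eqref{e:notsimple} and Lemma~\ref{l:moments} gives
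\[ \E_m|S|^2=(1+o(1))V',\qquad\E_m|S|^4\le(2+o(1))(V')^2. \]
By the Paley--Zygmund inequality, $|S|^2\ge\frac12\E_m|S|^2$ with conditional probability at least $1/8-o(1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Fix $\Phi^*$, $\kappa$ and $B_0$. For each $m$, let
\[ \tau=\exp(m^{3/2}),\qquad n=\lceil B_0m^{3/2}\rceil, \]
so that $\tau\le e^{n/B_0}$. Choose $B\ge3+|\sigma|$ large enough, in terms of $B_0$ and $\kappa$, that $N\ge n/\kappa$ and $(1-\kappa)^N\le4^{-n}$ for all $m$.

For statement \eqref{i:Zlarge} we take $S=Z_n(p,\sigma+i\tau)$. Then $V\asymp\Lambda(p,\sigma)^{2n}$, and \eqref{e:spread} holds with $\tilde p_a=p_a^2$ and $\tilde\sigma=2\sigma$.

For statement \eqref{i:zetalarge} we take
\[ S=\sum_{2k\le|w|\le N}\frac{\ell_w^n\,e^{-(3+i\tau)\ell_w}}{|w|}. \]
To check \eqref{e:spread}, let $\delta$ be the dimension of the attractor of $\Phi_0$. The function $\ell\mapsto\ell^ne^{-(3-\delta/2)\ell}$ on $(0,\infty)$ has maximum
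\[ M=\Big(\frac n{e(3-\delta/2)}\Big)^n,\qquad\text{attained at }\ T=\frac n{3-\delta/2}. \]
Hence $A_w^2\le M^2e^{-\delta\ell_w}\lesssim M^2\nu_{|w|}(w)$, where $\tilde p=\one$ and $\tilde\sigma=\delta$. On the other hand, if $r_w\le e^{-T}<r_{w^-}$ and $m$ is large, then $2k\le|w|\le N$ and $\ell_w=T+O(1)$. For these words $A_w^2\gtrsim N^{-2}M^2r_w^\delta$. So \eqref{e:stop} gives
\begin{equation}\label{e:Vlarge}
V\gtrsim N^{-2}M^2,
\end{equation}
and \eqref{e:spread} follows.

In either case, let $V(\Phi)$ denote the quantity $V$ computed for $\Phi$ in place of $\Phi_0$, and let $E_m$ be the event that $|S|^2\ge V(\Phi)/4$. This is a Borel condition on $\Phi$ which does not involve $\Phi^*$. By Lemma~\ref{l:anti} and \eqref{e:frozen}, we have $\PP_m(E_m)\ge1/10$ for all large $m$ and every admissible conditioning.

We claim that almost surely on the event $\Phi\in\cO_{2\kappa}$, infinitely many of the events $E_m$ occur. Fix $m_0$, and let $\Omega$ be the event that $\Phi\in\cO_{2\kappa}$ and $E_m$ fails for all $m\ge m_0$. Given $\eta>0$, choose an event $\Omega'$ depending on only finitely many levels of \eqref{e:H}, with $\PP(\Omega\mathbin\triangle\Omega')<\eta$. For large $m$, both $\Omega'$ and admissibility are determined by the levels other than $m$. On $\Omega$ the conditioning is admissible and $E_m$ fails. Therefore
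\[ \PP(\Omega)-\eta\le\PP(\Omega\cap\Omega')\le\tfrac9{10}\PP(\Omega')\le\tfrac9{10}(\PP(\Omega)+\eta). \]
Since $\eta$ is arbitrary, $\PP(\Omega)=0$, which proves the claim. Statement \eqref{i:Zlarge} follows immediately.

For statement \eqref{i:zetalarge}, note that the argument for \eqref{e:Vlarge} applies equally to $\Phi$. From now on $\delta$ and $M$ refer to $\Phi$. By Stirling's formula, whenever $E_m$ occurs we have
\[ |S|\gtrsim N^{-1}M\ge e^{-o(n)}\,n!\,(3-\delta/2)^{-n}. \]
Moreover,
\[ (-1)^n(\log\zeta)^{(n)}(3+i\tau)=\sum_{w\ne\varnothing}\frac{\ell_w^n\,e^{-(3+i\tau)\ell_w}}{|w|}, \]
so it remains to estimate the words omitted from $S$. Since $\ell^n\le n!\,e^\ell$ and $\sum_{|w|=h}r_w\lesssim1$, the words with $|w|>N$ contribute at most
\[ n!\sum_{|w|>N}e^{-2\ell_w}\lesssim n!\,(1-\kappa)^N\le n!\,4^{-n}. \]
The words with $|w|<2k$ contribute $O((2k\log(1/\kappa))^n)$, which is also $O(n!\,4^{-n})$ because $k=o(n)$. Both contributions are exponentially smaller than the lower bound for $|S|$. This proves statement \eqref{i:zetalarge}. Letting $\kappa$ and $B_0$ range over countable sets completes the proof.
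\end{proof}

\begin{thebibliography}{99}

\bibitem{ABRS} A.~Algom, S.~Ben Ovadia, F.~Rodriguez Hertz and M.~Shannon, \emph{Fourier decay and non-decay for pseudo-affine self-conformal measures}, arXiv:2607.22001.

\bibitem{AHW} A.~Algom, F.~Rodriguez Hertz and Z.~Wang, \emph{Polynomial Fourier decay and a cocycle version of Dolgopyat's method for self conformal measures}, arXiv:2306.01275.

\bibitem{BB} S.~Baker and A.~Banaji, \emph{Self-similar and self-conformal measures with slow Fourier decay}, arXiv:2602.05593.

\bibitem{BS} S.~Baker and T.~Sahlsten, \emph{Spectral gaps and Fourier dimension for self-conformal measures with overlaps}, arXiv:2306.01389.

\bibitem{BR} V.~Baladi and D.~Ruelle, \emph{Sharp determinants}, Invent. Math. \textbf{123} (1996), 553--574.

\bibitem{BD1} J.~Bourgain and S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017), 744--771.

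\bibitem{BD2} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem{CMN} I.~Calder\'on, M.~Magee and F.~Naud, \emph{Spectral gap for random Schottky surfaces}, preprint, 2024.

\bibitem{Dol} D.~Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998), 357--390.

\bibitem{Eks} F.~Ekstr\"om, \emph{Fourier dimension of random images}, Ark. Mat. \textbf{54} (2016), 455--471.

\bibitem{Fal} K.~Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem{FW} F.~Faure and T.~Weich, \emph{Global normal form and asymptotic spectral gap for open partially expanding maps}, Comm. Math. Phys. \textbf{356} (2017), 755--822.

\bibitem{Gos} L.~Gossart, \emph{Flat traces for a random partially expanding map}, preprint, 2019.

\bibitem{HSY} B.~R.~Hunt, T.~Sauer and J.~A.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

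\bibitem{JN} D.~Jakobson and F.~Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012), 352--368.

\bibitem{LS} F.~Lequen and T.~Sahlsten, \emph{Quantitative Fourier decay for Patterson--Sullivan measures of dimension larger than $1/2$}, arXiv:2607.18010.

\bibitem{Nau1} F.~Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 116--153.

\bibitem{Nau2} F.~Naud, \emph{Density and location of resonances for convex co-compact hyperbolic surfaces}, Invent. Math. \textbf{195} (2014), 723--750.

\bibitem{Nau3} F.~Naud, \emph{On the rate of mixing of circle extensions of Anosov maps}, J. Spectr. Theory \textbf{9} (2019), 791--824.

\bibitem{PS} M.~Pollicott and R.~Sharp, \emph{Exponential error terms for growth functions on negatively curved surfaces}, Amer. J. Math. \textbf{120} (1998), 1019--1042.

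\bibitem{Rue} D.~Ruelle, \emph{An extension of the theory of Fredholm determinants}, Publ. Math. IH\'ES \textbf{72} (1990), 175--193.

\bibitem{Sah} T.~Sahlsten, \emph{Fourier transforms and iterated function systems}, arXiv:2311.00585.

\bibitem{SS} T.~Sahlsten and C.~Stevens, \emph{Fourier transform and expanding maps on Cantor sets}, arXiv:2009.01703.

\bibitem{Sim} B.~Simon, \emph{Trace ideals and their applications}, second edition, American Mathematical Society, 2005.

\bibitem{Tsu} M.~Tsujii, \emph{The error term of the prime orbit theorem for expanding semiflows}, Ergodic Theory Dynam. Systems \textbf{38} (2018), 1954--2000.

\end{thebibliography}

\end{document}
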